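# Isomorphic Artin groups with non-isomorphic Coxeter groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every previously solved case of the isomorphism problem, two Artin groups are isomorphic exactly when their defining graphs differ by diagram twists. We show that this fails in general. An Artin group does not even determine its Coxeter group, and the number of Coxeter groups belonging to one Artin group can grow superexponentially with the rank. The same construction gives non-isomorphic Coxeter groups, and non-isomorphic Artin groups, with isomorphic profinite completions. In the other direction, we use Fioravanti's theorem on Coxeter groups to prove, for all Artin groups, the conjecture of Brady, McCammond, Mühlherr and Neumann that twists suffice when the conjugacy classes of the generators are fixed.

## 1. Introduction

Let $\Gamma$ be a finite simplicial graph with vertex set $S$ and edge labels $m_{ss'}\ge2$. Put $m_{ss'}=\infty$ for non-adjacent vertices. The Artin group $A_\Gamma$ is generated by $S$, with one relation $ss's\cdots=s'ss'\cdots$ for each edge, both sides having length $m_{ss'}$. Adding the relations $s^2=1$ gives the Coxeter group $W_\Gamma$.

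A subset $T\subseteq S$ generates subgroups $A_T$ and $W_T$, which are the Artin and Coxeter groups of the induced subgraph [vdL]. Their conjugates are called *parabolic*. The set $T$ is *spherical* if $W_T$ is finite, and $\Gamma$ is of *FC type* if every clique is spherical.

The isomorphism problem asks when $A_\Gamma\cong A_\Lambda$. The known source of such isomorphisms is the *diagram twist* [BMMN]. Suppose $S=Y\sqcup K\sqcup K^\perp\sqcup Y'$, where $K$ is irreducible and spherical, $K^\perp$ consists of the other generators commuting with $K$, and no edge joins $Y$ to $Y'$. Conjugating $Y'$ by the Garside element of $A_K$ gives a new Artin generating set, possibly with a different graph. Graphs related by a sequence of these moves are *twist equivalent*. The same move works in $W_\Gamma$, so twist equivalent graphs have isomorphic Artin groups and isomorphic Coxeter groups.

### Previous results

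The isomorphism problem has been solved for:

- right-angled Artin groups, by Droms [Dr];
- spherical type, by Paris [Pa];
- large type, by Vaskou [V1, V2] and Martin–Vaskou [MV], following Crisp [Cr];
- some families of even Artin groups, by Blasco-García and Paris [BGP];
- affine type, by Hughes, Ng, Ragosta, Scherich and Verberne [HNRSV].

In each class, isomorphic groups have twist equivalent graphs. Three general problems arise.

1. If $A_\Gamma\cong A_\Lambda$, must $\Gamma$ and $\Lambda$ be twist equivalent? This is asked, for example, by Jones, Mangioni and Sartori [JMS, Introduction]. A positive answer would solve the isomorphism problem.
2. If $A_\Gamma\cong A_\Lambda$, must at least $W_\Gamma\cong W_\Lambda$? Blasco-García and Paris [BGP] point out that no counterexample was known.
3. Are the graphs twist equivalent when the two generating sets have the same set of conjugates? This is [BMMN, Conjecture 8.2], called the *weak twist conjecture* in [JMS].

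For Coxeter groups, Fioravanti [Fi] recently proved Mühlherr's twist conjecture, completing the solution of their isomorphism problem.

### New results

Our main theorem answers the first two questions negatively.

**Theorem A.** *There are graphs $\Gamma,\Lambda$ of FC type, with 11 vertices and all edges labelled 2 or 3, such that $A_\Gamma\cong A_\Lambda$ and $W_\Gamma\not\cong W_\Lambda$. In particular, $\Gamma$ and $\Lambda$ are not twist equivalent.*

*Moreover, for every $k\ge2$ there are at least*
$$\frac{(2k)!}{2\cdot48^k\,k!}=k^{(1+o(1))k}$$
*graphs of this kind on $10k+1$ vertices with isomorphic Artin groups and pairwise non-isomorphic Coxeter groups.*

The construction also decides whether finite quotients distinguish these groups from one another. They do for right-angled Artin and Coxeter groups [KW], for irreducible spherical Artin groups [GHP, HNRSV], and for many further families of Coxeter groups [HMV]. Hughes, Möller and Varghese also show that a hyperbolic Coxeter group of FC type shares its profinite completion with only finitely many Coxeter groups [HMV]. To our knowledge, no failure of rigidity within either class was known.

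**Theorem B.** *There are two non-isomorphic virtually free Coxeter groups of rank 10 with isomorphic profinite completions. The Artin groups of the same two graphs are also non-isomorphic and have isomorphic profinite completions. In both classes there are arbitrarily large finite families of pairwise non-isomorphic groups with a common profinite completion.*

The third question has a positive answer.

**Theorem C.** *Let $S$ and $X$ be Artin generating sets of the same group, with arbitrary graphs $\Gamma$ and $\Lambda$. If every element of $X$ is conjugate to an element of $S\cup S^{-1}$, then $\Gamma$ and $\Lambda$ are twist equivalent. In particular, the weak twist conjecture holds for all Artin groups.*

The corresponding statement for Coxeter groups is false because of angle deformations [RT]. Our contribution to Theorem C is to show that these cannot arise from Artin generating sets; the deep input is [Fi].

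The graphs in Theorem A are chordal, and their Artin groups have abelianisation $\mathbb Z^2$. Within the chordal FC class, this is the smallest possible abelianisation.

**Theorem D.** *Let $\Gamma$ and $\Lambda$ be chordal graphs of FC type, and suppose $A_\Gamma$ has abelianisation $\mathbb Z$. Then $A_\Gamma\cong A_\Lambda$ if and only if $\Gamma$ and $\Lambda$ are twist equivalent.*

Theorems C and D rely on the preprint [Fi]. Theorems A and B do not.

### The example

Both graphs in Theorem A have vertices $s_1,\dots,s_5,a_1,a_2,a_3,b_1,b_2,t$. Each is the union of three cliques: the $s_i$ with the $a_j$, the $s_i$ with the $b_j$, and the $s_i$ with $t$. The edges drawn below have label 3. All other edges of these cliques have label 2.

```
both graphs:  s1 - a1 - s2 - a2 - s3        s4 - a3 - s5
Γ only:                 s2 - b1 - s3 - b2 - s4
Λ only:                           s3 - b1 - s4 - b2 - s5
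```

If $c$ is drawn between $s_i$ and $s_j$, the braid relations show that conjugation by $\hat c=cs_is_jc$ interchanges $s_i$ and $s_j$ and fixes the other $s_k$. Hence the elements
$$g=\hat a_1\hat a_2\hat b_2\hat a_3\in A_\Gamma,\qquad g'=\hat a_1\hat a_2\hat b_1\hat a_3\in A_\Lambda$$
both conjugate $s_i$ to $s_{i+1}$, with indices modulo 5. So do $v=gt\in A_\Gamma$ and $u=g't\in A_\Lambda$.

Define $\Phi:A_\Gamma\to A_\Lambda$ and $\Psi:A_\Lambda\to A_\Gamma$ by fixing every $s_i$ and $a_j$ and setting
$$\Phi(b_j)=u^{-1}b_ju,\quad \Phi(t)=\Phi(g)^{-1}u,\qquad \Psi(b_j)=vb_jv^{-1},\quad \Psi(t)=\Psi(g')^{-1}v.$$
This makes sense because $g$ and $g'$ do not involve $t$. The relations involving the $b_j$ are preserved because $u$ and $v$ shift indices. The images of $t$ commute with every $s_i$. Finally, $\Phi(v)=u$ and $\Psi(u)=v$, so the two maps are mutually inverse.

Sections 2 and 3 generalise this isomorphism, and Section 4 shows that the Coxeter groups differ.

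**Conventions on trees.** Actions on trees are without inversions. We use the following facts from [Se, §I.6].

- Finite groups fix a vertex.
- An element commuting with a hyperbolic element acts on its axis by a translation.
- A product of two commuting elliptic elements is elliptic.
- (Serre's lemma.) If finitely many elements and their pairwise products are elliptic, they have a common fixed vertex.

## 2. The exchange lemma

Let $\iota:L\to H$ and $\kappa:L\to K$ be embeddings of finitely generated groups, and let $\sigma\in\operatorname{Aut}(L)$. Consider the two amalgams
$$G_1=\langle H,K\mid \kappa(l)=\iota(l)\rangle,\qquad G_2=\langle H,K\mid \kappa(l)=\iota(\sigma l)\rangle.$$
Here and below, $l$ ranges over $L$. Put $G_i^+=\langle G_i,t\mid [t,\iota(l)]=1\rangle$.

**Lemma 2.1.** *Suppose that for both $i=1$ and $i=2$ there is $g_i\in G_i$ with $g_i\iota(l)g_i^{-1}=\iota(\sigma l)$ for all $l$. Then:*

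1. *$G_1^+\cong G_2^+$.*
2. *$G_1$ and $G_2$ have isomorphic profinite completions. So do $G_1^+/\langle\!\langle t^2\rangle\!\rangle$ and $G_2^+/\langle\!\langle t^2\rangle\!\rangle$.*

*Proof.* (1) Replacing the generator $t$ by $u=g_it$ gives
$$G_i^+\cong\langle G_i,u\mid u\iota(l)u^{-1}=\iota(\sigma l)\rangle.\tag{$*$}$$
In this presentation for $i=1$, replace each generator $k\in K$ by $k'=uku^{-1}$. The relation $\kappa(l)=\iota(l)$ becomes $\kappa(l)'=u\iota(l)u^{-1}$. In the presence of the relation displayed in $(*)$, this is equivalent to $\kappa(l)'=\iota(\sigma l)$. We have obtained the presentation $(*)$ for $i=2$.

(2) Let $F$ be a finite group. For a homomorphism $f:H\to F$, let $N_i(f)$ be its number of extensions to $G_i$. Thus $N_1(f)$ counts the homomorphisms $f':K\to F$ with $f'\kappa=f\iota$, and $N_2(f)$ counts those with $f'\kappa=f\iota\sigma$.

Suppose one of these numbers is non-zero. Then $f$ extends to some $G_i$, and the image of $g_i$ is an element of $F$ conjugating $f\iota$ to $f\iota\sigma$. Conjugation by this element is a bijection between the two sets being counted. So $N_1(f)=N_2(f)$ for every $f$. Summing over $f$ gives
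$$|\operatorname{Hom}(G_1,F)|=|\operatorname{Hom}(G_2,F)|.$$
For the groups $G_i^+/\langle\!\langle t^2\rangle\!\rangle$, weight each $f$ by the number of elements of order at most 2 centralising $f\iota(L)$. The sums again agree.

By induction on $|F|$, equal numbers of homomorphisms give equal numbers of epimorphisms. Finitely generated groups with the same finite quotients have isomorphic profinite completions [DFPR]. ∎

Part (1) is related to slide moves in graphs of groups [Fo], and to the fact that generating tuples can become Nielsen equivalent after stabilisation. Part (2) is in the spirit of Gaschütz's lemma. Regluing amalgams of finite groups without changing the profinite completion was studied in [GZ].

## 3. A family of graphs

Let $P$ be a partition of $\{1,\dots,n\}$, and let $\operatorname{Sym}(P)\le\operatorname{Sym}(n)$ be the subgroup preserving each block.

Define a complete graph $\Gamma(P)$ as follows. Its vertices are $s_1,\dots,s_n$, together with one *connector* for each pair $i<j$ of consecutive elements of a block. That connector is joined to $s_i$ and $s_j$ by edges labelled 3. All other edges are labelled 2.

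A block of size $d$ gives a Coxeter diagram of type $A_{2d-1}$. Writing $\mathrm{Br}_r$ for the braid group on $r$ strands, we have
$$A_{\Gamma(P)}=\prod_{\beta\in P}\mathrm{Br}_{2|\beta|},\qquad W_{\Gamma(P)}=\prod_{\beta\in P}\operatorname{Sym}(2|\beta|).$$

For two partitions $P,Q$, let $\Gamma(P,Q)$ be obtained by gluing $\Gamma(P)$ to $\Gamma(Q)$ along $s_1,\dots,s_n$. The two sets of connectors are disjoint, and there are no edges between them. Let $\Gamma^+(P,Q)$ be obtained by adding a vertex $t$, joined to each $s_i$ by an edge labelled 2 and to nothing else. Both graphs are chordal and of FC type.

Call $(P,Q)$ **admissible** if $\operatorname{Sym}(P)$ and $\operatorname{Sym}(Q)$ generate $\operatorname{Sym}(n)$, and each partition has at most $n-2$ blocks. The first condition says that no proper non-empty subset is a union of blocks of both partitions.

Two pairs $(P,Q)$ and $(P',Q')$ are compared in two ways, in each case after possibly interchanging $P'$ and $Q'$.

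- They are **similar** if there are permutations $\sigma,\tau$ with $P'=\sigma P$ and $Q'=\tau Q$. This depends only on block sizes.
- They are **equivalent** if one can take $\sigma=\tau$.

**Theorem 3.1.** *Let $(P,Q)$ and $(P',Q')$ be admissible. Write $\Gamma,\Gamma^+$ for the graphs of the first pair and $\Lambda,\Lambda^+$ for those of the second.*

1. *$A_{\Gamma^+}\cong A_{\Lambda^+}$ if and only if the pairs are similar.*
2. *Each of the following holds if and only if the pairs are equivalent:*
$$W_{\Gamma^+}\cong W_{\Lambda^+},\qquad W_\Gamma\cong W_\Lambda,\qquad A_\Gamma\cong A_\Lambda.$$
3. *If the pairs are similar, then in each of the three cases in (2) the two groups have isomorphic profinite completions.*

We treat Artin and Coxeter groups together. Write $G_P$ for either $A_{\Gamma(P)}$ or $W_{\Gamma(P)}$, and put $L=\langle s_1,\dots,s_n\rangle$. Accordingly, $L$ is $\mathbb Z^n$ or $(\mathbb Z/2)^n$. The group of $\Gamma(P,Q)$ is $G_P*_LG_Q$. We regard $\operatorname{Sym}(n)$ as a subgroup of $\operatorname{Aut}(L)$ by $\sigma(s_i)=s_{\sigma(i)}$.

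**Lemma 3.2.** *If $g\in G_P$ and $gLg^{-1}\le L$, then $g$ normalises $L$ and acts on it as an element of $\operatorname{Sym}(P)$. Every element of $\operatorname{Sym}(P)$ arises in this way.*

*Proof.* Let $i$ belong to the block $\beta$. The element $gs_ig^{-1}$ lies in $L$ and in the direct factor belonging to $\beta$, so it equals $\prod_{j\in\beta}s_j^{k_j}$.

In the Coxeter case it is a transposition, and the $s_j$ are disjoint transpositions. So it is one of the $s_j$.

In the Artin case its square is a pure braid, and $k_j$ is the linking number of the two strands belonging to $s_j$. A conjugate of $s_i^2$ has exactly one non-zero linking number, equal to 1. So again $gs_ig^{-1}=s_j$ for some $j\in\beta$. This proves the first assertion.

For the second, let $c$ be the connector of $i$ and $j$, and put $\hat c=cs_is_jc$. Then
$$\hat c\,s_i=cs_j(s_ics_i)=(cs_jc)s_ic=s_jcs_js_ic=s_j\hat c.$$
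Symmetrically, $\hat c\,s_j=s_i\hat c$. Also $\hat c$ commutes with the other $s_k$. So $\hat c$ induces the transposition $(i\,j)$, and these transpositions generate $\operatorname{Sym}(P)$. ∎

**Lemma 3.3.** *For every $\sigma\in\operatorname{Sym}(n)$, there is an isomorphism $G_P\to G_{\sigma P}$ restricting to $\sigma$ on $L$.*

*Proof.* Write $\sigma=\sigma_0\tau$, where $\tau\in\operatorname{Sym}(P)$ and $\sigma_0$ is increasing on each block of $P$. By Lemma 3.2, $\tau$ extends to an inner automorphism of $G_P$. The permutation $\sigma_0$ extends to an isomorphism of labelled graphs $\Gamma(P)\to\Gamma(\sigma P)$. ∎

*Proof of Theorem 3.1(3) and of the "if" statements.* Suppose the pairs are equivalent. The isomorphisms given by Lemma 3.3 for $P$ and for $Q$ agree on $L$, so they combine to an isomorphism of the amalgams. This extends by $t\mapsto t$. Thus all four groups attached to a pair depend only on its equivalence class.

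Now suppose the pairs are similar. By the preceding paragraph, we may assume $P'=P$ and $Q'=\sigma Q$. Apply Section 2 with $H=G_P$, $K=G_Q$ and the standard embeddings of $L$. Then $G_1$ is the group of $\Gamma$. By Lemma 3.3, $G_2$ is isomorphic to the group of $\Lambda$ by a map that is the identity on $G_P$.

Both pairs are admissible. By Lemma 3.2, every permutation of the $s_i$ is therefore induced by a conjugation in $G_1$, and also by a conjugation in $G_2$. So Lemma 2.1 applies. In the Artin case, the groups $G_i^+$ are $A_{\Gamma^+}$ and $A_{\Lambda^+}$. In the Coxeter case, the groups $G_i^+/\langle\!\langle t^2\rangle\!\rangle$ are $W_{\Gamma^+}$ and $W_{\Lambda^+}$. ∎

## 4. Distinguishing the groups

We now prove the "only if" statements of Theorem 3.1.

**Lemma 4.1.** *Suppose $P$ has at most $n-2$ blocks. In any action of $G_P$ on a tree with abelian edge stabilisers, $G_P$ fixes a unique vertex.*

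*Proof.* Uniqueness holds because $G_P$ is non-abelian. In the Coxeter case $G_P$ is finite, so it fixes a vertex.

Consider the Artin case. The centraliser of a hyperbolic element acts on its axis by translations with abelian kernel, so it is metabelian. The group $\mathrm{Br}_3$ contains a non-abelian free group. Hence every element commuting with a copy of $\mathrm{Br}_3$ is elliptic.

Let $x,y$ be standard generators with $m_{xy}=3$, belonging to the block $\beta$. We claim that $\langle x,y\rangle$ commutes with a copy of $\mathrm{Br}_3$. If another block has size at least 2, use its direct factor. Otherwise $|\beta|\ge3$. Then $\{x,y\}$ is conjugate in $\mathrm{Br}_{2|\beta|}$ to the first two standard braid generators, which commute with the fourth and fifth. This proves the claim, so $x$, $y$ and $xy$ are elliptic.

The remaining generators come from singleton blocks. They are central, so they too are elliptic. Products of commuting generators are then elliptic, and Serre's lemma gives a fixed vertex. ∎

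We use this in the following form. Suppose a group $G$ acts on trees $\mathcal T$ and $\mathcal T'$ with abelian edge stabilisers, and every vertex stabiliser is isomorphic to a group as in Lemma 4.1. For a vertex $v$ of $\mathcal T$, let $f(v)$ be the vertex of $\mathcal T'$ fixed by $\operatorname{Stab}(v)$. Define $f'$ symmetrically. Since $\operatorname{Stab}(v)$ fixes $f'f(v)$, uniqueness gives $f'f(v)=v$. Likewise $ff'$ is the identity. Hence
$$f\text{ is an equivariant bijection of vertex sets, and }\operatorname{Stab}(f(v))=\operatorname{Stab}(v).\tag{$**$}$$

**Proposition 4.2.** *If $(P,Q)$ and $(P',Q')$ are admissible and $G_P*_LG_Q\cong G_{P'}*_{L'}G_{Q'}$, then the pairs are equivalent.*

*Proof.* Identify the two groups. Let $\mathcal T,\mathcal T'$ be the two Bass–Serre trees, and let $f$ be as in $(**)$.

*Step 1: nested edge stabilisers of $\mathcal T$ are equal.* Two adjacent edges differ by an element fixing their common vertex. For such edges the claim follows from Lemma 3.2. In general, if $\operatorname{Stab}(e)$ fixes another edge, it fixes every edge between the two. The claim follows by induction along this path.

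*Step 2: $f$ is an isomorphism of trees.* Let $e=[v,w]$ be an edge of $\mathcal T$, and let $e'$ be any edge of the segment $[f(v),f(w)]$. Then $\operatorname{Stab}(e)\le\operatorname{Stab}(e')$. By $(**)$, the group $\operatorname{Stab}(e')$ fixes two distinct vertices of $\mathcal T$, so it fixes an edge of $\mathcal T$. Step 1 now gives $\operatorname{Stab}(e)=\operatorname{Stab}(e')$.

Extend $f$ equivariantly by mapping each edge linearly onto the corresponding segment. Any other edge at $v$ has the form $ge$ with $g\in\operatorname{Stab}(v)\setminus\operatorname{Stab}(e)$. By the equality just proved, $g$ moves the first edge of $f(e)$. So $f(e)$ and $f(ge)$ leave $f(v)$ in different directions.

Thus $f$ is a locally injective map of trees, and hence is injective. Every vertex of $\mathcal T'$ is already the image of a vertex of $\mathcal T$, so no segment $f(e)$ has an interior vertex. Therefore $f$ is an isomorphism.

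*Step 3: recovering the partitions.* By Step 2, after a conjugation and possibly an interchange of $P'$ and $Q'$, the given isomorphism carries $G_P,G_Q,L$ onto $G_{P'},G_{Q'},L'$. In particular, both pairs have the same $n$.

By Lemma 3.2, the resulting isomorphism $L\to L'$ conjugates $\operatorname{Sym}(P)$ to $\operatorname{Sym}(P')$ and $\operatorname{Sym}(Q)$ to $\operatorname{Sym}(Q')$. By admissibility, it induces an automorphism $\alpha$ of $\operatorname{Sym}(n)$.

A permutation with $c$ cycles has a fixed subspace of dimension $c$ in $L/L^2=\mathbb F_2^n$. So the transpositions are exactly the permutations whose fixed subspace has codimension one. Hence $\alpha$ preserves transpositions, and is therefore inner, say conjugation by $\tau$. The blocks of a partition $P$ are the orbits of $\operatorname{Sym}(P)$, so $\tau P=P'$ and $\tau Q=Q'$. ∎

**Proposition 4.3.** *For an admissible pair, the abstract group $W_{\Gamma^+(P,Q)}$ determines $W_{\Gamma(P,Q)}$ up to isomorphism.*

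*Proof.* The group $W^+=W_{\Gamma^+(P,Q)}$ is the amalgam over $L$ of the three finite groups $G_P$, $G_Q$ and $C=L\times\langle t\rangle$. Let $\Omega$ be the set of involutions of $W^+$ that lie in no non-abelian finite subgroup. This set depends only on the abstract group.

Every involution is conjugate into $G_P$, $G_Q$ or $C$. The first two groups are non-abelian, so each element of $\Omega$ is conjugate into $C\setminus L=tL$.

Conversely, in the Bass–Serre tree, every edge at the vertex of $C$ has stabiliser $L$, because $C$ is abelian. So an element of $tL$ fixes only that vertex, and every finite subgroup containing it lies in $C$. Thus $\Omega$ consists exactly of the conjugates of the elements of $tL$.

For $l\in L$, imposing the relation $tl=1$ eliminates $t$ and makes the relations involving $t$ redundant. Therefore $W^+/\langle\!\langle\omega\rangle\!\rangle\cong W_{\Gamma(P,Q)}$ for every $\omega\in\Omega$. ∎

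*End of the proof of Theorem 3.1.* Propositions 4.2 and 4.3 complete part (2).

For part (1), view $A_{\Gamma^+}$ as the fundamental group of a graph of groups with two vertices, carrying $G_P$ and $G_Q$. There is one edge between them and one loop, with stable letter $t$. Both edge groups are $L$. Do the same for $A_{\Lambda^+}$.

If these groups are isomorphic, then $(**)$ gives $G_P\cong G_{P'}$ and $G_Q\cong G_{Q'}$, up to interchange. Isomorphic spherical Artin groups have isomorphic graphs [Pa], so the block sizes agree. ∎

**Proof of Theorems A and B.** Take $n=5$ and
$$P=123\,|\,45,\qquad Q=1\,|\,234\,|\,5,\qquad Q'=1\,|\,2\,|\,345.$$
The pairs $(P,Q)$ and $(P,Q')$ are admissible and similar. They are not equivalent, because the two blocks of size three meet in two points in the first pair and in one point in the second.

The graphs $\Gamma^+(P,Q)$ and $\Gamma^+(P,Q')$ are those of the introduction, and Theorem 3.1 gives the first assertion of Theorem A. Deleting $t$ gives the rank 10 examples of Theorem B. Their Coxeter groups are amalgams of finite groups, hence virtually free.

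For large families, take $n=4k$ and fix $P$ with blocks $P_j$ of size four, indexed by $j\in\mathbb Z/k$. Form $Q$ by putting the first element of $P_j$ and the second element of $P_{j+1}$ into a block $Q_j$, and then distributing the remaining $2k$ elements, two to each block. This gives $(2k)!/2^k$ partitions $Q$. All the pairs $(P,Q)$ are admissible and similar.

The stabiliser of $P$ in $\operatorname{Sym}(n)$ has order $24^kk!$. Allowing for interchange, each equivalence class contains at most $2\cdot24^kk!$ of these pairs. So there are at least $(2k)!/(2\cdot48^kk!)$ classes. Each graph $\Gamma^+(P,Q)$ has $4k+3k+3k+1$ vertices. Theorem 3.1 now gives the remaining assertions. ∎

## 5. Isomorphisms that preserve the generators up to conjugacy

We use the following theorem.

**Theorem (Fioravanti [Fi]).** *Let $S$ and $X$ be Coxeter generating sets of a finitely generated Coxeter group. Suppose every spherical subset of $X$ with at most two elements is conjugate to a subset of $S$. Then $S$ and $X$ differ by finitely many elementary twists and a conjugation. In particular, their graphs are twist equivalent.*

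We also use two standard facts about Coxeter groups.

- **(R1)** A reflection belongs to a parabolic subgroup if and only if its root lies in the span of the roots of that subgroup.
- **(R2)** Two distinct reflections generating a finite group lie in a finite parabolic subgroup of rank two.

For (R2), conjugate the two reflections into a finite standard parabolic subgroup, and take the pointwise stabiliser there of the intersection of their mirrors.

Write $g\mapsto\bar g$ for the projection $A\to W$. The next lemma is an algebraic form of the retraction of Godelle and Paris [GP]. We include a proof.

Fix $T\subseteq S$, and let $M$ be the set of shortest representatives of the cosets $W_Tw$. For $w\in M$ and $s\in S$, Deodhar's lemma [GePf, Lemma 2.1.2] says that either $ws\in M$, or $ws=rw$ for some $r\in T$. Define a permutation of $A_T\times M$ by
$$(a,w)\cdot s=\begin{cases}(a,ws)&\text{if }ws\in M,\\ (ar,w)&\text{if }ws=rw\text{ with }r\in T.\end{cases}$$

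**Lemma 5.1.** *These permutations define a right action of $A$. For $g$ with $\bar g\in W_T$, the formula $(1,1)\cdot g=(\rho(g),1)$ defines a homomorphism*
$$\rho:\{g\in A:\bar g\in W_T\}\to A_T$$
*with $\overline{\rho(g)}=\bar g$. If such a $g$ is conjugate in $A$ to an element of $S$, then $\rho(g)$ is conjugate in $A_T$ to an element of $T$.*

*Proof.* Acting by $s$ multiplies the element $\bar aw\in W$ on the right by $s$. Apply a positive word $s_1\cdots s_k$ to $(a,w)$, and put $d_i=s_1\cdots s_{i-1}s_is_{i-1}\cdots s_1\in W$. Then
$$\text{a letter is appended to the first coordinate at step }i\iff wd_iw^{-1}\in W_T.\tag{$\dagger$}$$

Consider a braid relation of length $m$ between $s$ and $s'$. For either side, the $d_i$ run once through the $m$ reflections of $W_{\{s,s'\}}$. So both sides append the same number of letters. By (R1), this number is $0$, $1$ or $m$.

If it is $0$ or $1$, the result is determined by the image of the word in $W$, so the two sides agree. If it is $m$, then $w$ never changes, and the appended words are the two alternating words in $wsw^{-1},ws'w^{-1}\in T$. These two generators have label $m$, so the two sides again agree. Hence we have an action.

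The action commutes with left multiplication by $A_T$ on the first coordinate. It follows that $\rho$ is a homomorphism, and the first sentence of the proof gives $\overline{\rho(g)}=\bar g$.

Finally, let $g=hsh^{-1}$ with $\bar g\in W_T$, and write $(1,1)\cdot h=(a,w)$. Then $wsw^{-1}\in W_T$, so $(a,w)\cdot s=(ar,w)$ for some $r\in T$. Hence $\rho(g)=ara^{-1}$. ∎

**Proof of Theorem C.** The abelianisation of $A$ is free abelian, with one basis element for each component of the graph formed by $S$ and the odd-labelled edges. Generators in one component are conjugate. The elements of $X$ map to basis elements or their inverses, and they generate. So every component occurs, and each element of $S$ is conjugate to an element of $X\cup X^{-1}$.

The squares of $S$ and the squares of $X$ therefore have the same normal closure. The quotient $W$ has two Coxeter generating sets $\bar S$ and $\bar X$, with graphs $\Gamma$ and $\Lambda$ and with the same reflections. By Fioravanti's theorem, it suffices to show that for each edge $\{x,y\}$ of $\Lambda$, the pair $\{\bar x,\bar y\}$ is conjugate into $\bar S$.

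Let $m$ be the label of this edge, and put $H=\langle\bar x,\bar y\rangle$. By (R2), $H$ lies in a finite $\bar S$-parabolic subgroup $D$ of rank two. In turn, $D$ lies in an $\bar X$-parabolic subgroup $H'$ of rank two. By (R1), $H=H'$, so $H=D$.

After conjugating $x$ and $y$ simultaneously, we may assume that $H=W_T$, where $T=\{r,s\}\subseteq S$ and $m_{rs}=m$. If $m=2$, then $H$ contains only two reflections, and we are done.

Assume $m\ge3$. Put $x'=\rho(x)$ and $y'=\rho(y)$. By Lemma 5.1, each of these elements of $A_T$ has exponent sum $\pm1$. They satisfy the braid relation of length $m$, so $(x'y')^m$ commutes with both. They do not commute with each other, since their images generate $H$.

Let $Z$ be the centre of $A_T$. It is generated by a power of $rs$, and
$$A_T/Z\cong\begin{cases}\mathbb Z/2*\mathbb Z/m&\text{if }m\text{ is odd},\\ \mathbb Z*\mathbb Z/(m/2)&\text{if }m\text{ is even}.\end{cases}$$
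In both cases the second factor is generated by $rs$. Centralisers of non-trivial elements of this quotient are cyclic. If $(x'y')^m\notin Z$, then $\langle x',y'\rangle$ would be cyclic modulo a central subgroup, hence abelian. So $(x'y')^m\in Z$.

The image of $x'y'$ in $A_T/Z$ thus has order dividing $m$, so it is conjugate into the second factor. Hence $x'y'$ is conjugate in $A_T$ to $(rs)^j$ for some integer $j$. Exponent sums give $2j\in\{-2,0,2\}$, and $j\ne0$ because $\bar x\ne\bar y$.

Therefore $\bar x\bar y=(\bar r\bar s)^{\pm1}$. This says that the mirrors of $\bar x$ and $\bar y$ bound a chamber of the dihedral group $W_T$. So $\{\bar x,\bar y\}$ is conjugate to $\{\bar r,\bar s\}$. ∎

## 6. Chordal graphs of FC type with cyclic abelianisation

We use three results on parabolic subgroups.

- **(P1)** In a spherical Artin group, if a non-zero power of $g$ lies in a parabolic subgroup, then so does $g$ [CGGW].
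- **(P2)** In FC type, the intersection of two spherical parabolic subgroups is a spherical parabolic subgroup [MW].
- **(P3)** A parabolic subgroup contained in $A_T$ is a parabolic subgroup of $A_T$ [BP]. In particular, strictly descending chains of parabolic subgroups are finite.

**Proof of Theorem D.** Only the forward implication needs proof. Let $S$ and $X$ be Artin generating sets of one group $A$, with graphs $\Gamma$ and $\Lambda$. Since the abelianisation is $\mathbb Z$, each graph is connected by its odd-labelled edges. So the elements of $S$ are all conjugate, and so are the elements of $X$.

The maximal cliques of a connected chordal graph form the vertices of a tree, in which the cliques containing any given vertex of the graph span a subtree. Hence $A$ acts on a tree $\mathcal T_S$ whose vertex stabilisers are the conjugates of the groups $A_K$, for $K$ a maximal clique of $\Gamma$. Each edge stabiliser is a proper parabolic subgroup of both adjacent vertex stabilisers. Define $\mathcal T_X$ in the same way.

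By (P1), if $g$ fixes a vertex and $g^k$ fixes an incident edge, with $k\neq0$, then $g$ fixes that edge. It follows that $\operatorname{Fix}(g^k)=\operatorname{Fix}(g)$ in both trees.

*Step 1: the two trees have the same vertex stabilisers.* Suppose that the elements of $X$ are hyperbolic in $\mathcal T_S$. For an edge $\{x,y\}$ of $\Lambda$ with odd label $m$, the group $\langle x,y\rangle$ is generated by $xy$ and $\Delta=(xy)^{(m-1)/2}x$. Both are roots of its central element $z=(xy)^m=\Delta^2$.

If $z$ were elliptic, both roots would fix $\operatorname{Fix}(z)$, and $x$ would be elliptic. So $z$ is hyperbolic, and $x$ and $y$ have the same axis as $z$. By connectedness, all elements of $X$ translate along one line. This gives a non-zero homomorphism $A\to\mathbb Z$ vanishing on elliptic elements. That is impossible, since the elements of $S$ are elliptic.

Thus every element of $X$ is elliptic. Now let $\{x,y\}$ be any edge of $\Lambda$, with label $m$. If $xy$ were hyperbolic, then $x$ and $y$ would act on its axis by translations, since they commute with $(xy)^m$. Being elliptic, both would fix the axis pointwise, a contradiction.

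By Serre's lemma, every clique of $\Lambda$ fixes a vertex of $\mathcal T_S$. The symmetric statement also holds. In both trees, the vertex stabilisers are exactly the maximal subgroups fixing a vertex, so they coincide.

If one graph is complete, then $A$ is a vertex stabiliser and the other graph is complete too. Both are then spherical, and [Pa] gives $\Gamma\cong\Lambda$. Assume from now on that neither is complete.

*Step 2: recognising the generators.* By (P2) and (P3), there is a minimal non-trivial subgroup $D$ among the finite intersections of vertex stabilisers. It is a spherical parabolic subgroup for both generating sets. By minimality, distinct conjugates of $D$ intersect trivially. So an element centralising a non-trivial element of $D$ normalises $D$.

After conjugating, $D=A_T$ with $\varnothing\ne T\subsetneq S$. Choose $s\in T$ and $u\in S\setminus T$ with $m=m_{su}$ odd. Suppose that there is some $r\in T\setminus\{s\}$.

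If $m_{ru}=2$, then $u$ normalises $D$. This gives $usu\in W_T$, which is false because $usu$ is a reduced word involving $u$. So $m_{ru}\ne2$, and for the same reason $rur\notin W_{\{s,u\}}$.

The element $z=(su)^m$ commutes with $s$, so $zrz^{-1}\in A_T$. Apply the action of Lemma 5.1 for the subset $\{u\}$. The reflections $d_i$ of the word $(su)^m$ run twice through the reflections of $W_{\{s,u\}}$. By $(\dagger)$ we have $(1,1)\cdot z=(u^2,1)$. Also by $(\dagger)$, the element $z$ fixes $(u^2,r)$, because $rur\notin W_{\{s,u\}}$. Therefore
$$(1,1)\cdot zrz^{-1}=(u^2,r).$$
But $u\notin T$, so $A_T$ preserves the subset $\{1\}\times W_T$. This is a contradiction.

Hence $D$ is generated by a conjugate of an element of $S$. By symmetry, it is also generated by a conjugate of an element of $X$. So the elements of $X$ are conjugate to elements of $S\cup S^{-1}$, and Theorem C applies. ∎

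## 7. The remaining problem

Lemma 2.1 gives a move on arbitrary labelled graphs. Suppose the vertex set is $Y\sqcup U\sqcup Y'\sqcup\{t\}$, with no edges between $Y$ and $Y'$. Suppose $t$ is joined exactly to the vertices of $U$, by edges labelled 2. Reattach $Y'$ to $U$ through a label-preserving automorphism $\sigma$ of $U$. Call this an *exchange* if, both before and after the move, $\sigma$ is induced by a conjugation in the subgroup generated by the vertices other than $t$.

Exchanges preserve the Artin group. By Theorem A, they cannot always be replaced by twists, so any solution of the isomorphism problem must account for them. We do not know whether twists and exchanges together connect any two graphs with isomorphic Artin groups.

## References

[BGP] R. Blasco-García, L. Paris, *On the isomorphism problem for even Artin groups*, J. Algebra 607 (2022), 35–52.

[BMMN] N. Brady, J. McCammond, B. Mühlherr, W. Neumann, *Rigidity of Coxeter groups and Artin groups*, Geom. Dedicata 94 (2002), 91–109.

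[BP] M. Blufstein, L. Paris, *Parabolic subgroups inside parabolic subgroups of Artin groups*, Proc. Amer. Math. Soc. 151 (2023).

[CGGW] M. Cumplido, V. Gebhardt, J. González-Meneses, B. Wiest, *On parabolic subgroups of Artin–Tits groups of spherical type*, Adv. Math. 352 (2019).

[Cr] J. Crisp, *Automorphisms and abstract commensurators of 2-dimensional Artin groups*, Geom. Topol. 9 (2005), 1381–1441.

[DFPR] J. Dixon, E. Formanek, J. Poland, L. Ribes, *Profinite completions and isomorphic finite quotients*, J. Pure Appl. Algebra 23 (1982).

[Dr] C. Droms, *Isomorphisms of graph groups*, Proc. Amer. Math. Soc. 100 (1987).

[Fi] E. Fioravanti, *The Twist Conjecture and the Isomorphism Problem for Coxeter groups*, arXiv:2608.28348.

[Fo] M. Forester, *Deformation and rigidity of simplicial group actions on trees*, Geom. Topol. 6 (2002).

[GePf] M. Geck, G. Pfeiffer, *Characters of finite Coxeter groups and Iwahori–Hecke algebras*, Oxford University Press, 2000.

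[GHP] F. Gavazzi, I. Haladjian, L. Paris, *Smallest quotients and profinite rigidity of irreducible spherical type Artin groups*, arXiv:2609.25940.

[GP] E. Godelle, L. Paris, *$K(\pi,1)$ and word problems for infinite type Artin–Tits groups, and applications to virtual braid groups*, Math. Z. 272 (2012), 1339–1364.

[GZ] F. Grunewald, P. Zalesskii, *Genus for groups*, J. Algebra 326 (2011).

[HMV] S. Hughes, P. Möller, O. Varghese, *Profinite properties of Coxeter groups*, arXiv:2505.08701.

[HNRSV] S. Hughes, T. Ng, K. Ragosta, N. Scherich, Y. Verberne, *Spherical and affine Artin groups, finite quotients, and the isomorphism problem*, arXiv:2609.27171.

[JMS] O. Jones, G. Mangioni, G. Sartori, *A combination theorem for the twist conjecture for Artin groups*, arXiv:2507.13971.

[KW] R. Kropholler, G. Wilkes, *Profinite properties of RAAGs and special groups*, Bull. Lond. Math. Soc. 48 (2016).

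[MV] A. Martin, N. Vaskou, *Characterising large-type Artin groups*, arXiv:2305.05702.

[MW] R. Morris-Wright, *Parabolic subgroups in FC-type Artin groups*, J. Pure Appl. Algebra 225 (2021).

[Pa] L. Paris, *Artin groups of spherical type up to isomorphism*, J. Algebra 281 (2004).

[RT] J. Ratcliffe, S. Tschantz, *Chordal Coxeter groups*, Geom. Dedicata 136 (2008).

[Se] J.-P. Serre, *Trees*, Springer, 1980.

[V1] N. Vaskou, *The isomorphism problem for large-type Artin groups*, arXiv:2201.08329.

[V2] N. Vaskou, *Automorphisms of large-type free-of-infinity Artin groups*, Geom. Dedicata 219 (2025).

[vdL] H. van der Lek, *The homotopy type of complex hyperplane complements*, PhD thesis, Nijmegen, 1983.
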